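\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\SL{\mathrm{SL}}
\def\Mat{\mathrm{Mat}}
\def\rfrak{\mathfrak r}
\def\vare{\varepsilon}
\def\Sob{\mathcal S}
\def\En{\mathcal E}
\def\V{\mathcal V}
\def\sP{\mathsf P}
\def\sT{\mathsf T}
\def\sS{\mathsf S}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Polynomial effective equidistribution from pairs of planks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Lindenstrauss, Mohammadi and Wang on the equidistribution, at a polynomial rate, of expanding translates of unipotent orbits in arithmetic quotients of $\SL_2(\C)$ and $\SL_2(\R)\times\SL_2(\R)$.

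No incidence geometry, decoupling or sum-product estimate is needed. Their place is taken by an elementary inequality for two planks in $\R^3$.
\end{abstract}
\maketitle

\section{Introduction}

By Ratner's theorem \cite{Ratner}, every orbit of a one parameter unipotent group on a finite volume homogeneous space $G/\Gamma$ equidistributes in a periodic orbit of a subgroup of $G$. Shah \cite{Shah} deduced the corresponding statement for expanding translates of a fixed piece of such an orbit. Neither theorem provides a rate. For horospherical subgroups a rate can be extracted from mixing, see \cite{KM96}. For semisimple $G$, the first polynomial rate for individual orbits outside the horospherical case is due to Lindenstrauss, Mohammadi and Wang. It was announced in \cite{LMW1} and proved in \cite{LMW2}, following the density theorem of \cite{LM}. Other groups have since been treated in \cite{Yang, LMWY, Lin, LMY}, and random walks in \cite{BH}.

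These works follow a scheme that goes back to \cite{BFLM}. A closing lemma yields a small positive dimension, the dynamics increases this dimension, and the spectral gap converts large dimension into equidistribution. The middle step is the difficult one, and for the groups considered here it has rested on deep projection theorems. The proof in \cite{LMW2} uses the theorem of K\"aenm\"aki, Orponen and Venieri \cite{KOV}, hence Wolff's bounds for tangencies of circles. The streamlined proof in \cite{LMWY} uses the theorem of Gan, Guo and Wang \cite{GGW}, hence decoupling. The arguments of \cite{BH} and \cite{LMY} use Bourgain's projection theorem \cite{Bourgain} or its relatives. Our purpose is to give a proof that requires none of these.

\medskip

Let $G=\SL_2(\C)$ or $G=\SL_2(\R)\times\SL_2(\R)$. Let $H\simeq\SL_2(\R)$ be the group of real matrices in the first case and the diagonal in the second. In $H$, put
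\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}.
\]
Given a lattice $\Gamma\subset G$, we write $X=G/\Gamma$ and denote its invariant probability measure by $m_X$. A right invariant Riemannian metric on $G$ gives a distance $d_X$ on $X$, a volume on $H$-orbits, and an injectivity radius $\inj(x)$, which we truncate at $1$. An $H$-orbit is \emph{periodic} if its volume is finite. The letter $\Sob$ denotes a Sobolev norm, specified in \S\ref{sec:prelim}.

\begin{thm}\label{thm:main}
Let $\Gamma$ be arithmetic. There are $A,C,\kappa>0$, depending only on $X$, such that for all $x_0\in X$ and all $T\geq R\geq C\inj(x_0)^{-A}$, one of the following holds.
\begin{enumerate}
\item For all $\varphi\in C_c^\infty(X)$,
\[
\biggl|\int_0^1\varphi(a_{\log T}u_rx_0)\,dr-\int\varphi\,dm_X\biggr|\leq C\,\Sob(\varphi)R^{-\kappa}.
\]
\item Some point $x$ on a periodic $H$-orbit of volume at most $R$ satisfies $d_X(x,x_0)\leq R/T$.
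\end{enumerate}
\end{thm}

This is the main theorem of \cite{LMW1}, Theorem~1.1 there, as it was stated in February 2022. The lattice may be nonuniform or reducible. The versions proved in \cite{LMW2, LMWY} have an additional power of $\log T$ in part~(2), which our argument does not lose. We do not revisit the two companion theorems of \cite{LMW1}, on long unipotent orbits and on lattices with algebraic entries.

Three standard facts are quoted without proof: decay of matrix coefficients, quantitative non-divergence, and the structure of arithmetic lattices in $G$. The avoidance of periodic orbits and the closing lemma are proved in full.

\medskip

Here is the main idea. Transversally to $H$, the space $X$ looks like the adjoint representation of $H$ on $\R^3$. A long element of $H$ pulls a small ball back to a \emph{plank} tangent to the light cone; after rescaling its sides are $1\times\rho\times\rho^2$. One has to show that a measure of dimension $\alpha\in(0,3)$ gives a typical plank much less mass than $\rho^\alpha$, the bound for a ball of the same volume. The directions of the planks form only a curve, and this is why restricted projection theorems have been used.

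We take \emph{two} independent planks. Their intersection is a $\rho\times\rho^2\times\rho^2$ tube and their sum is a $1\times1\times\rho$ slab. The directions of the tube and of the slab depend on two parameters, and they fill open subsets of the sphere. Averaging over all directions, as in the classical work of Kaufman and Mattila \cite{Kaufman, Mattila}, bounds the masses of the tube and the slab by $\rho^{\alpha+\min(\alpha,2)}$ and $\rho^{\min(\alpha,1)}$. By submodularity, the product of these two masses controls the product of the masses of the planks. A typical plank therefore has mass at most about
\[
\rho^{\alpha+\frac12\min(\alpha,\,1,\,3-\alpha)}.
\]

A second simplification comes from measuring dimension by an $L^{1+\vare}$ norm. The gain then takes the form of a contraction inequality, valid for \emph{every} measure on $X$, for a step of \emph{fixed} length (Proposition~\ref{prop:contraction}). It can be iterated without decomposing the measure or tracking exceptional sets, and the cusps play no role in it.

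Several ingredients are borrowed. Estimating the mass of planks through submodularity is due to B\'enard and He \cite{BH}; see also \cite{BHZ, Lin}. Sums and intersections of random subspaces appear in He's work \cite{He}. In those papers the strict gain comes from Bourgain's theorem. Passing to transverse pairs is a familiar device in harmonic analysis, cf.\ \cite{TVV}. Section~\ref{sec:equi} follows \cite{Venkatesh, BH, LMWY}. Section~\ref{sec:dioph} uses a Margulis function \cite{EMM} for periodic orbits, as in \cite{LM, SS}, and \S\ref{sec:closing} adapts the closing lemmas of \cite{EMV, LM}. As far as we know, the reduction to unrestricted directions by a pair of planks, and the resulting contraction inequality, are new.

\section{Preliminaries}\label{sec:prelim}

To treat both groups at once, let $\K$ be $\C$ or $\R\times\R$. Let $z\mapsto\bar z$ be complex conjugation or the exchange of coordinates, and let $\mathsf j$ be $i$ or $(1,-1)$, respectively. Then $G=\SL_2(\K)$, $H=\{g:\bar g=g\}$, and
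\[
\mathrm{Lie}(G)=\mathfrak{sl}_2(\R)\oplus\rfrak,\qquad\rfrak=\mathsf j\,\mathfrak{sl}_2(\R).
\]
Matrices carry the operator norm $\|\cdot\|$, so $\|g^{-1}\|=\|g\|$ on $G$. Put $K=\mathrm{SO}(2)\subset H$ and $H_c=\{h\in H:\|h\|\leq c\}$ for $c\geq2$. On $\rfrak$ we use the Hilbert--Schmidt norm $|\cdot|$ of $\mathfrak{sl}_2(\R)$, which is $K$-invariant, and $B_\delta\subset\rfrak$ is the closed ball of radius $\delta$ about $0$. The volume of a subset $D$ of $\rfrak$ or of $G$ is written $|D|$, with Haar measure on $G$ normalized compatibly with $m_X$.

An exponent $\star$ stands for a positive number that depends only on $X$ and may change between occurrences. Implied constants depend only on $X$ and on the parameter $\vare$ introduced below, unless a subscript says otherwise.

Fix an integer $s_*$ so large that $(h,w)\mapsto h\exp w$ embeds $H\times B_{2^{-s_*}}$ in $G$. All scales $\delta$ will be at most $2^{-s_*}$. We have $|H_c\exp(D)|\asymp_c|D|$ for $D\subset B_\delta$. For small $\delta$, the Baker--Campbell--Hausdorff formula gives
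\begin{equation}\label{eq:BCH}
\exp(w)\exp(w')\in H_2\exp\bigl(w+w'+B_{O(\delta^2)}\bigr)\qquad(w,w'\in B_\delta).
\end{equation}

\subsection*{Three standard facts}
Theorem~\ref{thm:main} for a subgroup of finite index implies it for $\Gamma$, by lifting $x_0$ and $\varphi$. We may therefore pass to such a subgroup.

\smallskip
\emph{Arithmeticity.} Up to commensurability, $\Gamma$ is the image of the norm one group of an order $\mathcal O$ in a quaternion algebra over a number field, or in a product of two such algebras. Here $\mathcal O\otimes\R$ is the product of $\Mat_2(\K)$ and some copies of Hamilton's quaternions; see \cite[\S3]{Borel}. Letting $\Gamma$ act on $\mathcal O\simeq\Z^d$ by left multiplication, we may assume that $\Gamma$ is torsion free and acts on $\Z^d$ with an invariant splitting
\begin{equation}\label{eq:arith}
\R^d=\mathcal A\oplus\mathcal K.
\end{equation}
The action on $\mathcal A=\Mat_2(\K)$ is left multiplication, and the action on $\mathcal K$ is bounded. In particular, $\Gamma$ has $\ll M^\star$ elements of norm at most $M$. Put
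\[
\hgt(x)=\min\{\|g\|:x=g\Gamma\}.
\]
Then $\inj(x)\gg\hgt(x)^{-2}$, and reduction theory gives $\hgt(x)\ll\inj(x)^{-\star}$.

\smallskip
\emph{Decay of matrix coefficients} \cite[\S2.4]{KM96}. There are $0<\kappa_0<1$ and a Sobolev norm $\Sob$, dominating the supremum and Lipschitz norms, such that
\begin{equation}\label{eq:mixing}
\biggl|\int\varphi(u_rx)\overline{\varphi(x)}\,dm_X\biggr|\ll(1+|r|)^{-\kappa_0}\Sob(\varphi)^2
\end{equation}
for all $\varphi\in C_c^\infty(X)+\C$ of mean zero. Any such norm may be used in Theorem~\ref{thm:main}.

\smallskip
\emph{Non-divergence.} For $x\in X$, $0<\eta<1$ and $t\geq|\log\inj(x)|+O(1)$,
\begin{equation}\label{eq:nondiv}
\bigl|\{r\in[0,1]:\inj(a_tu_rx)<\eta^2\}\bigr|\ll\eta.
\end{equation}
This goes back to Margulis, Dani, and Kleinbock--Margulis \cite{KM98}. For the present form see \cite[Prop.~3.1]{LM}.

\subsection*{A random walk}
Let $\nu_n$ be the uniform measure on the elements
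\[
a_{n\log2}\,u_{j2^{-n}}=u_j\,a_{n\log2},\qquad0\leq j<2^n.
\]
These have norm $\asymp2^{n/2}$, and $\nu_m*\nu_n=\nu_{m+n}$. We write $\nu_nx$ for the law of $hx$ when $h$ has law $\nu_n$, and define $\nu_n\mu$ likewise for a measure $\mu$ on $X$. Put $P_t\varphi(x)=\int_0^1\varphi(a_tu_rx)\,dr$. Cutting $[0,1]$ into $2^n$ equal intervals gives
\begin{equation}\label{eq:split}
P_{t+n\log2}\varphi(x)=\int P_t\varphi\,d(\nu_nx).
\end{equation}
There is $0<\kappa_1\leq1$ such that, for all $x$ and all $n\geq0$,
\begin{equation}\label{eq:height}
\int\hgt^{\kappa_1}d(\nu_nx)\ll1+2^{-n}\hgt(x)^4.
\end{equation}
Indeed, if $2^n$ exceeds a large multiple of $\hgt(x)^2$, this follows from \eqref{eq:nondiv}, since $u_r$ with $r\in[0,1]$ changes heights by a bounded factor. Otherwise every point in the support has height $\ll\hgt(x)^2\ll2^{-n}\hgt(x)^4$.

\subsection*{The energy}
For a finite measure $\mu$ on $X$ and a bounded Borel set $\Omega\subset G$, let
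\[
\mu[\Omega x]=\int\#\{g\in\Omega:gx=y\}\,d\mu(y)
\]
be the mass of $\Omega x$ counted with multiplicity. By unfolding,
\begin{equation}\label{eq:unfold}
\int\varphi(x)\,\mu[\Omega x]\,dm_X(x)=\int\!\!\int_\Omega\varphi(g^{-1}y)\,dg\,d\mu(y).
\end{equation}
Let $0<\vare<1$; it will be fixed in \S\ref{sec:proof}. For a small neighborhood $D$ of $0$ in $\rfrak$, define
\[
\En_c(\mu,D)=\frac1{|D|}\int\mu[H_c\exp(D)x]^{1+\vare}\,dm_X(x),\qquad\En(\mu,\delta)=\En_2(\mu,B_\delta).
\]
These are convex functions of $\mu$. A bound $\En(\mu,\delta)\ll\delta^{\vare\alpha}$ expresses that $\mu$ has dimension at least $\alpha$ transversally to $H$ at scale $\delta$. Write $\Omega_\delta=H_2\exp(B_\delta)$.

\begin{lemma}\label{lem:energy}
\begin{enumerate}
\item If $\delta$ is small in terms of $c$, then $\En_c(\mu,B_{c\delta})\ll_c\En(\mu,\delta)$.
\item If $\mu$ is a probability measure, then
\[
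\En(\mu,\delta)\ll\int\mu[\Omega_\delta\Omega_\delta^{-1}y]^\vare\,d\mu(y)\ll\int\hgt^{\star\vare}d\mu.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega'=H_c\exp(B_{c\delta})$. A point $g'\in\Omega'$ lies in $\Omega_\delta g$ for every $g\in\Omega_\delta^{-1}g'$. Hence
\[
|\Omega_\delta|\,\mu[\Omega'x]\leq\int_{\Omega_\delta^{-1}\Omega'}\mu[\Omega_\delta gx]\,dg.
\]
By \eqref{eq:BCH} we have $\Omega_\delta^{-1}\Omega'\subset H_{4c}\exp(B_{O_c(\delta)})$, a set of volume $\ll_c|\Omega_\delta|$. Minkowski's inequality and the invariance of $m_X$ give~(1).

The first inequality in (2) follows from \eqref{eq:unfold} with $\varphi(x)=\mu[\Omega_\delta x]^\vare$. For the second, note that the multiplicities in $\mu[\Omega_\delta\Omega_\delta^{-1}y]$ are at most the number of $\gamma\in\Gamma$ with $\|\gamma\|\ll\hgt(y)^2$.
\end{proof}

\section{Large dimension implies equidistribution}\label{sec:equi}

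We start with the last step of the argument. A measure whose transversal dimension is close to $3$ can be smoothed into a density of moderate $L^{1+\vare}$ norm, and the spectral gap applies to that density.

\begin{proposition}\label{prop:equi}
Let $L\geq1$, and let $\mu$ be a probability measure on $X$ with $\En(\mu,\delta)\leq L\delta^{\vare(3-\kappa_0/4)}$. If $\delta^{-1/2}\leq e^t\leq2\delta^{-1/2}$, then for all $\varphi\in C_c^\infty(X)$,
\[
\biggl|\int P_t\varphi\,d\mu-\int\varphi\,dm_X\biggr|\ll L\,\Sob(\varphi)\,\delta^{\vare\kappa_0/32}.
\]
\end{proposition}

\begin{proof}
Subtracting a constant and rescaling, assume that $\int\varphi\,dm_X=0$ and $\Sob(\varphi)=1$. Let $q=(1+\vare)/\vare$ be the exponent dual to $1+\vare$, and let $\eta=\delta^{\kappa_0/16q}$. We may assume that $\eta$ is small. Put
\[
\Omega=\{h\in H:\|h-I\|\leq\eta\}\exp(B_\delta),\qquad F(x)=\mu[\Omega x]/|\Omega|.
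\]

We first check that $P_t\varphi$ is nearly constant on $\Omega^{-1}y$. For $w\in B_\delta$, moving $\exp(w)$ past $a_tu_r$ shows that $P_t\varphi(\exp(w)y)=P_t\varphi(y)+O(e^t\delta)$. For $h\in H$ with $\|h-I\|\leq\eta$, write $u_rh^{-1}=b_ru_{r'}$ with $b_r$ lower triangular. Then $b_r=I+O(\eta)$, and $r\mapsto r'$ is within $O(\eta)$ of the identity in $C^1([0,1])$. Since $a_tb_ra_{-t}=I+O(\eta)$, we get $P_t\varphi(h^{-1}y)=P_t\varphi(y)+O(\eta)$. By \eqref{eq:unfold}, therefore,
\[
\int P_t\varphi\,d\mu=\int P_t\varphi\cdot F\,dm_X+O(\eta+\delta^{1/2}).
\]

As $\Omega\subset\Omega_\delta$ and $|\Omega|\asymp\eta^3\delta^3$, the hypothesis gives $\|F\|_{1+\vare}\ll L\eta^{-3}\delta^{-\kappa_0/4q}$. By \eqref{eq:mixing},
\[
\|P_t\varphi\|_2^2\ll\int_0^1\!\!\int_0^1(1+e^t|r-r'|)^{-\kappa_0}\,dr\,dr'\ll\delta^{\kappa_0/2}.
\]
Since $\|P_t\varphi\|_\infty\ll1$ and $q\geq2$, it follows that $\|P_t\varphi\|_q\ll\delta^{\kappa_0/2q}$. H\"older's inequality now bounds $|\int P_t\varphi\cdot F\,dm_X|$ by $O(L\eta^{-3}\delta^{\kappa_0/4q})=O(L\eta)$. Finally, $\delta^{1/2}\leq\eta\leq\delta^{\vare\kappa_0/32}$.
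\end{proof}

\section{Propagating the Diophantine property}\label{sec:dioph}

In this section we show that, if part (2) of Theorem~\ref{thm:main} fails, then the walk started at $x_0$ is unlikely to end very near a periodic orbit of small complexity.

We describe these orbits by vectors. The group $G$ acts on
\[
W=\R I\oplus\rfrak\subset\Mat_2(\K)\qquad\text{by}\qquad g\cdot v=gv\bar g^{-1}.
\]
Let $v_\rfrak$ denote the component of $v$ in $\rfrak$. Then $H$ is the stabilizer of $I$, and $(h\cdot v)_\rfrak=\Ad(h)v_\rfrak$ for $h\in H$. Every $v$ in the quadric $Z=\{v\in W:\det v=1\}$ equals $g\cdot I$ for some $g$ with $\|g\|\ll\|v\|$. For $\K=\R\times\R$, we have $v=(v_1,v_1^{-1})$ and take $g=(v_1,I)$. For $\K=\C$, diagonalize the Hermitian matrix $iv\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$. Thus for $v\in Z$, the stabilizer $G_v$ is conjugate to $H$, and
\[
Y_v=\{g\Gamma:g\cdot v=I\}
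\]
is an $H$-orbit.

By \eqref{eq:arith}, $\Gamma$ acts on $\Mat_d(\Z)$ by conjugation. For $v\in W$, let $\iota(v)\in\Mat_d(\R)$ be the map which is $b\mapsto v\bar b$ on $\mathcal A$ and zero on $\mathcal K$. Then $\iota$ is injective and $\Gamma$-equivariant. It has a $\Gamma$-equivariant left inverse $\pi:\Mat_d(\R)\to W$: take the block in $\mathrm{End}(\mathcal A)$, and project it $G$-equivariantly to $\iota(W)$.

For $Q\geq2$, consider those $v\in Z$ with $\|v\|\leq Q$ which are fixed by two noncommuting elements of $\Gamma$ of norm at most $Q$. Let $\V_Q$ be the union of their $\Gamma$-orbits, and put
\[
\Delta_Q(g\Gamma)=\inf\{|(g\cdot v)_\rfrak|:v\in\V_Q\}\in[0,\infty].
\]
Recall that a discrete torsion free subgroup of $\SL_2(\R)$ is either cyclic or Zariski dense.

\begin{lemma}\label{lem:count}
\begin{enumerate}
\item For $M\geq1$, we have $\#\{v\in\V_Q:\|v\|\leq M\}\ll(QM)^\star$.
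\item For $v\in\V_Q$, the orbit $Y_v$ is periodic and $\vol(Y_v)\ll Q^\star$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v\in Z$, with $\|v\|\leq Q$, be fixed by noncommuting $\gamma_1,\gamma_2\in\Gamma$ of norm at most $Q$. The group $\Lambda$ they generate is Zariski dense in $G_v$, so its fixed space in $W$ is $\R v$. Thus the pair determines $\pm v$. There are $\ll Q^\star$ pairs, so it suffices to count in the single orbit $\Gamma\cdot v$.

The $\Lambda$-fixed matrices in $\Mat_d(\R)$ are the solutions of an integral linear system with coefficients $\ll Q^\star$. By Cramer's rule they are spanned by integral matrices of norm $\ll Q^\star$. Since $\iota(v)$ is a solution, one of these matrices, say $\xi$, has $\pi(\xi)\neq0$. Then $\pi(\xi)$ is a nonzero multiple of $v$.

As a $\Lambda$-module, $\mathcal A$ is a sum of copies of the irreducible unbounded representation $\R^2$, whereas $\mathcal K$ is bounded. Hence $\xi$ is block diagonal, $\xi=\xi_{\mathcal A}\oplus\xi_{\mathcal K}$. By Zariski density, $G_v$ fixes $\xi_{\mathcal A}$.

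Suppose now that $\gamma\in\Gamma$ and $\|\gamma\cdot v\|\leq M$. Choose $g\in G$ with $g\cdot v=\gamma\cdot v$ and $\|g\|\ll QM$. Then $\gamma\xi_{\mathcal A}\gamma^{-1}=g\xi_{\mathcal A}g^{-1}$, while $\|\gamma\xi_{\mathcal K}\gamma^{-1}\|\ll\|\xi\|$. So $\gamma\xi\gamma^{-1}$ is an integral matrix of norm $\ll(QM)^\star$. Its image under $\pi$ determines $\gamma\cdot v$, and (1) follows.

(2) By \eqref{eq:height} there is a set $X_0=\{\hgt\leq C\}$ such that $\nu_ny(X_0)\geq1/2$ whenever $2^n\geq\hgt(y)^4$. Integrate this over a compact piece of $Y_v$, with $n$ large. Since the volume on $Y_v$ is $H$-invariant, the piece has volume at most $2\vol(Y_v\cap X_0)$. Thus $\vol(Y_v)\leq2\vol(Y_v\cap X_0)$.

The set $Y_v\cap X_0$ is covered by the images of the sets $\{g:\|g\|\leq C,\ g\cdot v'=I\}$, where $v'\in\Gamma\cdot v$ and $\|v'\|\ll1$. Each of them is a bounded piece of a coset of $H$, and by (1) there are $\ll Q^\star$ of them.
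\end{proof}

\begin{proposition}\label{prop:avoid}
There are $A_1\geq10$ and $0<\kappa_2\leq1$, depending on $X$, with the following property. Suppose that
\begin{equation}\label{eq:standing}
T\geq R\geq(2\hgt(x_0))^{A_1}\quad\text{and part (2) of Theorem~\ref{thm:main} fails.}
\end{equation}
Let $2^n\geq T/R^{1/2}$, $2\leq Q\leq R^{1/A_1}$ and $0<\eta<1$. Then $\mu_n=\nu_nx_0$ satisfies
\[
\int\hgt^{\kappa_1}d\mu_n\ll1\qquad\text{and}\qquad\mu_n\{\Delta_Q\leq\eta\}\ll Q\eta^{\kappa_2}.
\]
\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq:height}, since $2^n\geq R^{1/2}$.

For $w\in\rfrak$, let $\mathsf j\,p_w(r)$ be the upper right entry of $\Ad(u_r)w$. Then $p_w$ is a real polynomial of degree at most two, whose largest coefficient is $\asymp|w|$. Therefore
\[
\Psi(w):=\int_0^1|p_w(r)|^{-1/3}\,dr\asymp|w|^{-1/3}.
\]
For $h=a_{\log2}u_{j/2}$ we have $p_{\Ad(h)w}(r)=2p_w((r+j)/2)$. This gives the identity
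\begin{equation}\label{eq:eigen}
\int\Psi(\Ad(h)w)\,d\nu_1(h)=2^{-1/3}\Psi(w).
\end{equation}
It is because \eqref{eq:eigen} is exact that no power of $\log T$ is lost.

Define $f:X\to[0,\infty]$ by
\[
f(g\Gamma)=\sum_{v\in\V_Q,\ |(g\cdot v)_\rfrak|\leq1}\Psi\bigl((g\cdot v)_\rfrak\bigr).
\]
For $v\in Z$, the condition $|(g\cdot v)_\rfrak|\ll1$ forces $\|v\|\ll\|g\|^2$. By Lemma~\ref{lem:count}, it therefore holds for $\ll(Q\hgt(x))^b$ vectors $v\in\V_Q$, where $x=g\Gamma$ and $b\geq1$ depends only on $X$. A vector which is counted in $f(hx)$ for some $h$ in the support of $\nu_1$, but not in $f(x)$, satisfies $|(g\cdot v)_\rfrak|\asymp1$. Hence \eqref{eq:eigen} gives
\[
\int f(hx)\,d\nu_1(h)\leq2^{-1/3}f(x)+O\bigl((Q\hgt(x))^b\bigr).
\]
Let $\beta=\kappa_1/b$. Since $t\mapsto t^\beta$ is concave and subadditive, this and \eqref{eq:height} yield
\[
\int f^\beta d\mu_{k+1}\leq2^{-\beta/3}\int f^\beta d\mu_k+O\bigl(Q(1+2^{-k}\hgt(x_0)^4)\bigr).
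\]
By iteration,
\begin{equation}\label{eq:iterate}
\int f^\beta d\mu_n\ll Q+2^{-\beta n/3}\bigl(f(x_0)^\beta+Q\hgt(x_0)^4\bigr).
\end{equation}

It remains to bound $f(x_0)$. Write $x_0=g\Gamma$. If $v\in\V_Q$ and $|(g\cdot v)_\rfrak|$ is small, then $\pm g\cdot v=\exp(2w)=\exp(w)\cdot I$ for some $w\in\rfrak$ with $|w|\ll|(g\cdot v)_\rfrak|$. Thus $\exp(-w)x_0\in Y_{\pm v}$. If $A_1$ is large, this orbit has volume at most $R$ by Lemma~\ref{lem:count}. So \eqref{eq:standing} implies $\Delta_Q(x_0)\gg R/T$, and hence
\[
f(x_0)\ll(Q\hgt(x_0))^b(T/R)^{1/3}.
\]
As $T/R\geq1$ and $2^{-n}T/R\leq R^{-1/2}$, the right side of \eqref{eq:iterate} is $\ll Q(1+\hgt(x_0)^4R^{-\beta/6})$. This is $\ll Q$ if $A_1\geq24/\beta$. Finally, $f\gg\eta^{-1/3}$ on $\{\Delta_Q\leq\eta\}$, so Markov's inequality gives the claim with $\kappa_2=\beta/3$.
\end{proof}

\section{A closing lemma}\label{sec:closing}

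The next proposition provides the initial dimension. Near returns of the walk produce elements of $\Gamma$. If these do not all commute, the starting point is close to a periodic orbit. If they commute, there are few of them.

\begin{proposition}\label{prop:closing}
There is $D\geq1$, depending on $X$, with the following property. Let $m\geq1$, $Q=2^{Dm}$ and $\delta\leq Q^{-2}$. If $\hgt(x)\leq2^{m/10}$ and $\Delta_Q(x)>Q\delta$, then
\[
\En(\nu_mx,\delta)\ll2^{-\vare m/2}.
\]
\end{proposition}

\begin{proof}
Write $x=g\Gamma$ with $\|g\|\leq2^{m/10}$, and let $\Omega=\Omega_\delta\Omega_\delta^{-1}$. By Lemma~\ref{lem:energy}(2) and Jensen's inequality, $\En(\nu_mx,\delta)\ll(4^{-m}N)^\vare$. Here $N$ is the number of triples $(h,h',\gamma)$, with $h,h'$ in the support of $\nu_m$ and $\gamma\in\Gamma$, such that
\[
h'\lambda h^{-1}\in\Omega,\qquad\text{where }\lambda=g\gamma g^{-1}.
\]
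Let $\Sigma$ be the set of $\gamma$ that occur. They satisfy $\|\lambda\|\ll2^m$ and $\|\gamma\|\ll2^{2m}$.

Fix $\gamma\in\Sigma$. Each $h$ admits $O(1)$ choices of $h'$, because two choices differ by some $u_j$ with $j\in\Z$. If $h=a_{m\log2}u_r$ occurs, then $\|\lambda h^{-1}\|\ll2^{m/2}$, and the second column of this matrix shows that $\lambda\binom{-r}{1}$ is bounded. If this holds for two values $r,r'$, then $\|\lambda\|\ll|r-r'|^{-1}$. So there are $\ll2^m/\|\lambda\|$ choices of $h$, and
\begin{equation}\label{eq:N}
4^{-m}N\ll2^{-m}\sum_{\gamma\in\Sigma}\|g\gamma g^{-1}\|^{-1}.
\end{equation}

Next we find a vector fixed by $\Sigma$. Elements of $\Omega$ move $I\in W$ by $O(\delta)$, so $\lambda\cdot I=I+O(2^m\delta)$. Thus $v=g^{-1}\cdot I$ satisfies $\|\gamma\cdot v-v\|\ll2^{2m}\delta$ for all $\gamma\in\Sigma$. Consider the linear map
\[
\mathcal L(\xi)=(\gamma\xi\gamma^{-1}-\xi)_{\gamma\in\Sigma}\qquad(\xi\in\Mat_d(\R)).
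\]
Then $\mathcal L^*\mathcal L$ is an integral $d^2\times d^2$ matrix of norm $\ll2^{\star m}$. The product of its nonzero eigenvalues is a positive integer, so each of them is $\gg2^{-\star m}$. Hence $\iota(v)$ is within $O(2^{\star m}\delta)$ of $\ker\mathcal L$. Apply $\pi$ to the nearest point of the kernel, and rescale the result to have determinant one. If $D$ is large, we obtain $v'\in Z$, fixed by $\Sigma$, with
\[
\|v'\|\leq Q\qquad\text{and}\qquad|(g\cdot v')_\rfrak|\leq Q\delta.
\]
We may also assume that all elements of $\Sigma$ have norm at most $Q$. Since $\Delta_Q(x)>Q\delta$, we have $v'\notin\V_Q$. Therefore the elements of $\Sigma$ commute.

It follows that $\Sigma$ generates a cyclic subgroup $\langle\gamma_0\rangle$ of $G_{v'}\simeq\SL_2(\R)$. If $\gamma_0=I$, the sum in \eqref{eq:N} is $1$. Otherwise $\gamma_0$ has infinite order, so its trace is real and at least $2$ in absolute value. The Cayley--Hamilton theorem then gives
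\[
\gamma_0^k-\gamma_0^{-k}=c_k(\gamma_0-\gamma_0^{-1})\qquad\text{with }c_k\in\R,\ |c_k|\geq|k|.
\]
Moreover $\|\gamma_0-\gamma_0^{-1}\|\gg1$, for otherwise $\gamma_0^2\neq I$ would be close to $I$. Hence $\|g\gamma_0^kg^{-1}\|\gg|k|2^{-m/5}$. In particular, only exponents $|k|\ll2^{2m}$ occur in $\Sigma$, and the sum in \eqref{eq:N} is $\ll m2^{m/5}$. In both cases $4^{-m}N\ll2^{-m/2}$.
\end{proof}

\begin{corollary}\label{cor:initial}
There are $\omega_0,\vare_0>0$, depending on $X$, with the following property. Assume \eqref{eq:standing} and $\vare\leq\vare_0$. If $2^n\geq T/R^{1/4}$, $s\geq s_*$ and $2^s\leq R^{1/A_1}$, then
\[
\En(\mu_n,2^{-s})\ll2^{-\vare\omega_0s}.
\]
\end{corollary}

\begin{proof}
Choose $\vare_0\leq\kappa_1/10$ so small that the exponent $\star\vare$ in Lemma~\ref{lem:energy}(2) is at most $\kappa_1/2$. Let $m=\lfloor\kappa_2s/3D\rfloor$. If $m=0$, the claim follows from that lemma and Proposition~\ref{prop:avoid}.

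Otherwise put $Q=2^{Dm}$ and $\delta=2^{-s}$. Then $\delta\leq Q^{-2}$ and $Q(Q\delta)^{\kappa_2}\leq2^{-m}$. Let $E$ be the set of $x$ with $\hgt(x)>2^{m/10}$ or $\Delta_Q(x)\leq Q\delta$. Proposition~\ref{prop:avoid} applies at time $n-m$, and gives $\mu_{n-m}(E)\ll2^{-\kappa_1m/10}$. By convexity,
\[
\En(\mu_n,\delta)\leq\int\En(\nu_mx,\delta)\,d\mu_{n-m}(x).
\]
Off $E$ the integrand is $\ll2^{-\vare m/2}$ by Proposition~\ref{prop:closing}. By Lemma~\ref{lem:energy}(2) and the Cauchy--Schwarz inequality, the integral over $E$ is
\[
\ll\mu_{n-m}(E)^{1/2}\Bigl(\int\hgt^{\kappa_1}d\mu_n\Bigr)^{1/2}\ll2^{-\kappa_1m/20}\leq2^{-\vare m/2}.
\]
The corollary follows with $\omega_0=\kappa_2/6D$.
\end{proof}

\section{Increasing the dimension}\label{sec:increase}

Throughout this section $0<\omega\leq1$ and $0<\vare\leq\omega/100$. The following proposition is the heart of the proof. It involves no assumption on the measure.

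\begin{proposition}\label{prop:contraction}
There are integers $\ell\geq1$ and $s_0\geq s_*+\ell$ such that, for every finite measure $\mu$ on $X$, every $\alpha\in[\omega,3-\omega]$ and every integer $s\geq s_0$,
\[
2^{\vare\alpha s}\En(\nu_\ell\mu,2^{-s})\leq\frac12\,\max_{s'\in\Z,\ |s'-s|\leq\ell}2^{\vare\alpha s'}\En(\mu,2^{-s'}).
\]
\end{proposition}

We first prove two lemmas in $\rfrak\simeq\R^3$, and then transfer them to $X$. Implied constants in this section do not depend on $\ell$ or $\alpha$.

\subsection*{Two planks}
The first lemma is a form of submodularity.

\begin{lemma}\label{lem:submod}
Let $\sP_1,\sP_2\subset\rfrak$ be symmetric convex bodies, and put $\sT=2\sP_1\cap2\sP_2$ and $\sS=2\sP_1+\sP_2$. Every probability measure $\sigma$ on $\rfrak$ satisfies
\[
\int\frac{\sigma(w+\sP_1)\,\sigma(w+\sP_2)}{\sigma(w+\sT)\,\sigma(w+\sS)}\,d\sigma(w)\leq1.
\]
\end{lemma}

\begin{proof}
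Let $E_{y,z}=(y+\sP_1)\cap(z+\sP_2)$. The integral equals
\[
\iint\biggl(\int_{E_{y,z}}\frac{d\sigma(w)}{\sigma(w+\sT)\,\sigma(w+\sS)}\biggr)d\sigma(z)\,d\sigma(y).
\]
If $w\in E_{y,z}$, then $w+\sT\supset E_{y,z}$ and $w+\sS\supset y+\sP_1+\sP_2$. So the inner integral is at most $1/\sigma(y+\sP_1+\sP_2)$. It vanishes unless $z\in y+\sP_1+\sP_2$. Now integrate over $z$.
\end{proof}

For an angle $\theta$, consider the orthonormal frame
\[
e_\pm(\theta)=\tfrac1{\sqrt2}(\cos\theta,\sin\theta,\pm1),\qquad e_0(\theta)=(-\sin\theta,\cos\theta,0).
\]
We choose orthonormal coordinates on $\rfrak$ in which $K$ acts by the rotations about the third axis, and in which $\Ad(a_{-t})$ multiplies $e_+(0),e_0(0),e_-(0)$ by $e^t,1,e^{-t}$. Given $\ell\geq1$, put $\rho=2^{-\ell}$ and
\[
\sP_\theta=\bigl\{w:|\langle w,e_+(\theta)\rangle|\leq1,\ |\langle w,e_0(\theta)\rangle|\leq\rho,\ |\langle w,e_-(\theta)\rangle|\leq\rho^2\bigr\}.
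\]
Below, $d\theta$ is the uniform probability measure on the circle.

\begin{lemma}\label{lem:planks}
Let $\alpha\in[\omega,3-\omega]$. Every finite measure $\sigma$ on $B_{1/2}$ satisfies
\[
\iint\sigma(w+\sP_\theta)^\vare\,d\theta\,d\sigma(w)\ll\rho^{\vare(\alpha+\omega/4)}\sum_{i=0}^{2\ell}2^{\vare\alpha i}\int\sigma(w+B_{2^{-i}})^\vare\,d\sigma(w).
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\sigma$ is a probability measure. Write $|y|_*=\max(|y|,\rho^2)$, and for $w\in B_{1/2}$ put
\[
J(w)=\int\sigma(w+\sP_\theta)^\vare\,d\theta,\qquad M(w)=\int|w'-w|_*^{-\alpha}\,d\sigma(w').
\]
Then $J\leq1\leq M$. Also $M(w)\ll\sum_{i=0}^{2\ell}2^{\alpha i}\sigma(w+B_{2^{-i}})$. As $t\mapsto t^\vare$ is subadditive, it suffices to prove that
\begin{equation}\label{eq:goal}
\int J\,d\sigma\ll\rho^{\vare(\alpha+\omega/4)}\int M^\vare\,d\sigma.
\end{equation}

Let $\theta,\psi$ be independent uniform angles. Then so are $\theta_1=\theta+\psi$ and $\theta_2=\theta-\psi$. Put $\tau=\rho^{6\vare}$, and call the pair \emph{transverse} if $|\sin\psi|\geq\tau$. The remaining pairs have probability $O(\tau)$. We write $\mathbb E$ for the integral over the transverse pairs. Let $\sT$ and $\sS$ be as in Lemma~\ref{lem:submod}, with $\sP_i=\sP_{\theta_i}$.

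\smallskip
\emph{The tube and the slab.} The plank $\sP_{\theta}$ lies within $2\rho$ of the line $\R e_+(\theta)$, and within $\rho^2$ of the plane $e_-(\theta)^\perp$. For a transverse pair, the two lines make an angle $\gg\tau$, and so do the two planes. Put
\[
n_\pm=(\cos\theta,\sin\theta,\pm\cos\psi).
\]
The two planes meet in $\R n_+$, and the two lines span $n_-^\perp$. Consequently:
\begin{itemize}
\item $\sT$ lies in $B_{O(\rho/\tau)}$, and within $O(\rho^2/\tau)$ of the line $\R n_+$;
\item $\sS$ lies within $O(\rho)$ of the plane $n_-^\perp$.
\end{itemize}
On the transverse pairs, the law of $n_\pm$ has density $O(\tau^{-1})$ on the cylinder $S^1\times[-1,1]$. Hence the direction of $n_\pm$ has density $O(\tau^{-1})$ on the sphere.

\smallskip
\emph{Averaging over directions.} A uniformly random line through $0$ passes within $\eta$ of a given point $y$ with probability $O((\eta/|y|)^2)$. For a random plane the probability is $O(\eta/|y|)$. Let $\alpha'=\min(\alpha,1)$ and $\alpha''=\min(\alpha,2)$, so that $\alpha'+\alpha''\geq\alpha+\omega$. For $|y|\leq1$ we obtain
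\[
\mathbb E\,1_{\sS}(y)\ll\tau^{-1}(\rho/|y|_*)^{\alpha'}\leq\tau^{-1}\rho^{\alpha'}|y|_*^{-\alpha}.
\]
The quantity $\mathbb E\,1_{\sT}(y)$ vanishes unless $|y|_*\ll\rho/\tau$. In that range, since $0\leq\alpha-\alpha''\leq1$,
\[
\mathbb E\,1_{\sT}(y)\ll\tau^{-3}(\rho^2/|y|_*)^{\alpha''}\ll\tau^{-4}\rho^{\alpha+\alpha''}|y|_*^{-\alpha}.
\]
Take $y=w'-w$ and integrate both bounds over $w'$. This gives
\begin{equation}\label{eq:Kaufman}
\mathbb E\,\sigma(w+\sT)\cdot\mathbb E\,\sigma(w+\sS)\ll\tau^{-5}\rho^{2\alpha+\omega}M(w)^2.
\end{equation}

\smallskip
\emph{Back to one plank.} Let $\Phi(w)$ be the result of applying $\mathbb E$ to the integrand in Lemma~\ref{lem:submod}. Then $\int\Phi\,d\sigma\leq1$, so $\Phi\leq\tau^{-1}$ outside a set of $\sigma$-measure at most $\tau$. Since $3\vare\leq1$, H\"older's inequality gives
\begin{align*}
J(w)^2&\leq O(\tau)+\mathbb E\bigl[\bigl(\sigma(w+\sP_1)\,\sigma(w+\sP_2)\bigr)^\vare\bigr]\\
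&\leq O(\tau)+\bigl(\Phi(w)\cdot\mathbb E\,\sigma(w+\sT)\cdot\mathbb E\,\sigma(w+\sS)\bigr)^\vare.
\end{align*}
Use this together with \eqref{eq:Kaufman} where $\Phi\leq\tau^{-1}$, and use $J\leq1$ elsewhere. The result is
\[
\int J\,d\sigma\ll\tau^{1/2}+\tau^{-3\vare}\rho^{\vare(\alpha+\omega/2)}\int M^\vare\,d\sigma.
\]
Here $\tau^{1/2}=\rho^{3\vare}\leq\rho^{\vare(\alpha+\omega/4)}$ and $\tau^{-3\vare}=\rho^{-18\vare^2}\leq\rho^{-\vare\omega/4}$. Since $M\geq1$, this proves \eqref{eq:goal}.
\end{proof}

\subsection*{Transfer to $X$}
For a symmetric convex body $D\subset\rfrak$ and a finite measure $\sigma$, we have
\begin{multline}\label{eq:compare}
\frac1{|D|}\int\sigma(w+D)^{1+\vare}\,dw\leq\int\sigma(y+2D)^\vare\,d\sigma(y)\\
\leq\frac1{|D|}\int\sigma(w+3D)^{1+\vare}\,dw.
\end{multline}
To see this, integrate the inequalities $\sigma(w+D)^\vare\leq\sigma(y+2D)^\vare\leq\sigma(w+3D)^\vare$ over the set $\{y-w\in D\}$ against $dw\,d\sigma(y)$.

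\begin{proof}[Proof of Proposition~\ref{prop:contraction}]
Let $\ell\geq1$, to be chosen at the end. Put $\delta=2^{-s}$, $r=\delta/\rho$ and $a=a_{\ell\log2}$. We take $s_0$ so large, in terms of $\ell$, that $r$ is much smaller than $\rho^2$. Then the errors $O(r^2)$ coming from \eqref{eq:BCH} are smaller than $r\rho^2$, the width of $r\sP_\theta$.

\smallskip
\emph{Step 1: from balls to planks.} Let $m_K$ be the Haar probability measure on $K$. There is an absolute constant $c\geq4$ such that, for all $h'\in H$,
\begin{equation}\label{eq:dominate}
\nu_\ell\{h:h'\in h^{-1}H_2\}\ll m_K\{k:h'\in H_c\,a^{-1}k\}.
\end{equation}
Indeed, the left side is $O(2^{-\ell})$, because the atoms of $\nu_\ell$ are the elements $u_ja$ with $j\in\Z$. It vanishes unless $\|h'\|\asymp2^{\ell/2}$. In that case $h'=k_1a_ta^{-1}k_2$ with $k_1,k_2\in K$ and $|t|\ll1$. Then $h'k^{-1}a$ is bounded whenever $k$ is within angle $2^{-\ell}$ of $k_2$, so the right side is $\gg2^{-\ell}$.

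The ball $B_\delta$ is $K$-invariant, and $\Ad(a^{-1})B_\delta\subset r\sP_0$. Thus \eqref{eq:dominate} gives
\begin{align*}
(\nu_\ell\mu)[H_2\exp(B_\delta)x]&\ll\int_K\mu[H_c\,a^{-1}k\exp(B_\delta)x]\,dm_K(k)\\
&\leq\int_K\mu[H_c\exp(r\sP_0)\,a^{-1}kx]\,dm_K(k).
\end{align*}
Note that $|r\sP_0|\asymp|B_\delta|$. By Jensen's inequality and the invariance of $m_X$,
\begin{equation}\label{eq:step1}
\En(\nu_\ell\mu,\delta)\ll\En_c(\mu,r\sP_0)=\En_c(\mu,r\sP_\theta)\qquad\text{for every }\theta.
\end{equation}
The equality holds because $H_c\exp(\Ad(k)D)=H_c\exp(D)k^{-1}$ for $k\in K$.

\smallskip
\emph{Step 2: from $X$ to $\rfrak$.} For $x\in X$, define a measure $\sigma_x$ on $B_{5r}$ by
\[
\sigma_x(E)=\mu[H_{2c}\exp(E)x]\qquad(E\subset B_{5r}).
\]
For $w\in B_r$ we have $w+2r\sP_\theta\subset B_{5r}$, and \eqref{eq:BCH} gives
\[
\mu[H_c\exp(r\sP_\theta)\exp(w)x]\leq\sigma_x(w+2r\sP_\theta).
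\]
Raise this to the power $1+\vare$, integrate over $x\in X$, and average over $w\in B_r$. By the invariance of $m_X$ and the first inequality in \eqref{eq:compare},
\[
\En_c(\mu,r\sP_\theta)\ll r^{-3}\iint\sigma_x(y+4r\sP_\theta)^\vare\,d\sigma_x(y)\,dm_X(x).
\]
Now average over $\theta$, and apply Lemma~\ref{lem:planks} to each $\sigma_x$, rescaled by the factor $1/(10r)$. With $\delta_i=2^{-i}r$, we conclude from \eqref{eq:step1} that
\begin{equation}\label{eq:step2}
\En(\nu_\ell\mu,\delta)\ll\rho^{\vare(\alpha+\omega/4)}\sum_{i=0}^{2\ell}2^{\vare\alpha i}\,\mathcal I_i,
\end{equation}
where
\[
\mathcal I_i=r^{-3}\iint\sigma_x(y+B_{10\delta_i})^\vare\,d\sigma_x(y)\,dm_X(x).
\]

\smallskip
\emph{Step 3: from $\rfrak$ back to $X$.} The quantity $\sigma_x(w+B_{15\delta_i})$ vanishes for $|w|>20r$. For $|w|\leq20r$, \eqref{eq:BCH} shows that it is at most $\mu[H_{4c}\exp(B_{16\delta_i})\exp(w)x]$. The second inequality in \eqref{eq:compare}, the invariance of $m_X$ and Lemma~\ref{lem:energy}(1) therefore give
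\[
\mathcal I_i\ll\En_{4c}(\mu,B_{16\delta_i})\ll\En(\mu,\delta_i).
\]
Since $\delta_i=2^{-s'}$ with $s'=s-\ell+i$, the estimate \eqref{eq:step2} becomes
\[
2^{\vare\alpha s}\En(\nu_\ell\mu,2^{-s})\leq C\,2^{-\vare\omega\ell/4}\sum_{|s'-s|\leq\ell}2^{\vare\alpha s'}\En(\mu,2^{-s'}),
\]
with $C$ independent of $\ell$. Choose $\ell$ so that $C(2\ell+1)2^{-\vare\omega\ell/4}\leq1/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Put $\omega=\min(\omega_0,\kappa_0/4)$ and $\vare=\min(\vare_0,\omega/100)$, and let $\ell$ and $s_0$ be given by Proposition~\ref{prop:contraction}. All of these depend only on $X$. Suppose that part~(2) of the theorem fails. Since $\hgt(x_0)\ll\inj(x_0)^{-\star}$, a suitable choice of $A$ and $C$ ensures that \eqref{eq:standing} holds and that $R$ is large in terms of $X$.

Let $S$ be the largest integer with $2^{\ell S}\leq R^{1/A_1}$. For integers $0\leq k<S$, put
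\[
\alpha_k=\min\Bigl(3-\omega,\ \omega+\frac1{\vare\ell}\log\frac S{S-k}\Bigr).
\]
We claim that there is $L\geq1$, depending only on $X$, such that
\begin{equation}\label{eq:induction}
\En(\mu_n,2^{-s})\leq L\,2^{-\vare\alpha_ks}\quad\text{if }2^n\geq2^{k\ell}TR^{-1/4}\text{ and }s_*\leq s\leq\ell(S-k).
\end{equation}
By Corollary~\ref{cor:initial}, we can choose $L$ so that \eqref{eq:induction} holds for $k=0$, and also for all $k$ when $s<s_0$. Suppose that it holds for some $k<S-1$. Let $2^n\geq2^{(k+1)\ell}TR^{-1/4}$ and $s_0\leq s\leq\ell(S-k-1)$. Proposition~\ref{prop:contraction}, applied to $\mu_{n-\ell}$ with $\alpha=\alpha_k$, gives
\[
\En(\mu_n,2^{-s})\leq\tfrac12L\,2^{-\vare\alpha_ks}\leq L\,2^{-\vare\alpha_{k+1}s},
\]
because
\[
\vare(\alpha_{k+1}-\alpha_k)s\leq(S-k-1)\log\frac{S-k}{S-k-1}\leq1.
\]
This proves \eqref{eq:induction}.

Now take $k=S-\lfloor e^{-3\vare\ell}S\rfloor$, so that $\alpha_k=3-\omega$, and let $\delta=2^{-\ell(S-k)}$. Then
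\[
R^{-1/10}\leq\delta\ll R^{-\kappa'},\qquad\text{where }\kappa'=e^{-3\vare\ell}/A_1.
\]
Write $\log T=t+n\log2$ with $n\in\Z$ and $\delta^{-1/2}\leq e^t<2\delta^{-1/2}$. Since $2^{k\ell}\leq R^{1/10}$ and $R$ is large,
\[
2^n\geq\tfrac12TR^{-1/20}\geq2^{k\ell}TR^{-1/4}.
\]
So \eqref{eq:induction} gives $\En(\mu_n,\delta)\leq L\delta^{\vare(3-\omega)}\leq L\delta^{\vare(3-\kappa_0/4)}$. By \eqref{eq:split} and Proposition~\ref{prop:equi},
\[
\int_0^1\varphi(a_{\log T}u_rx_0)\,dr=\int P_t\varphi\,d\mu_n=\int\varphi\,dm_X+O\bigl(\Sob(\varphi)\,\delta^{\vare\kappa_0/32}\bigr).
\]
This is part (1), with $\kappa=\vare\kappa_0\kappa'/32$.\qed

\end{document}
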